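\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor={blue},citecolor={blue}]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\d{{\rm d}}
\def\e{{\rm e}}
\def\E{\mathbb E}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\K{\mathbb K}
\def\X{\mathcal X}
\def\O{\mathcal O}
\def\one{\mathbf 1}
\def\eps{\varepsilon}
\def\Tr{\operatorname{Tr}}
\def\dv{\operatorname{div}}

\begin{document}
\title{On Stochastic Flows for Linear Parabolic Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let
$$
\d X=AX\d t+\sum_k B_kX\d W_k
$$
be a coercive linear equation on a Hilbert space, with noise operators that may be unbounded and of critical order. Under a weak growth condition on the eigenvalues, we show that it has a stochastic flow of bounded operators if and only if each scalar functional of the solution has a version that is a bounded functional of the initial value. The flow is then of trace class. We deduce that every coercive parabolic system with smooth, possibly random, coefficients in a smooth bounded domain has a flow, for any order and dimension and with no condition on the noise at the boundary. Coercivity alone is not enough. For the heat equation with gradient noise in dimension $d\ge2$ we find the optimal bound on the trace of the covariance that guarantees a flow, and above this bound we construct uniformly parabolic equations with no flow.
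\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $V\subset H\subset V^\star$ be a Gelfand triple of real separable infinite-dimensional Hilbert spaces, with $V$ compactly embedded in $H$. This paper is concerned with the equation
\begin{equation}\label{E11}
\d X=AX\d t+\sum_kB_kX\d W_k,\qquad t\ge s,\quad X(s)=x\in H.
\end{equation}
Here $W_k$ are independent real Wiener processes with respect to a filtration $(\mathfrak F_t)$ satisfying the usual conditions. The operators $A\in L(V,V^\star)$ and $B_k\in L(V,H)$ may depend on $(t,\omega)$ in a progressively measurable way. We write $|\cdot|$ for the norm of $H$, and $\langle\cdot,\cdot\rangle$ for both its scalar product and the duality between $V^\star$ and $V$. The pair $(A,B)$ is always assumed to be \emph{coercive}: there are $\delta,K>0$ such that for all $u\in V$ and all $(t,\omega)$,
\begin{equation}\label{E12}
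|Au|_{V^\star}^2+\sum_k|B_ku|^2\le K|u|_V^2,\qquad
2\langle Au,u\rangle+\sum_k|B_ku|^2\le-\delta|u|_V^2+K|u|^2.
\end{equation}
Then \eqref{E11} has a unique variational solution $X^x_s$, its paths are continuous in $H$, and It\^o's formula holds for $|X^x_s|^2$, see \cite{KR,LiuR}. The same is true if $x$ is $\mathfrak F_s$-measurable and a forcing $f\d t+\sum_kg_k\d W_k$ is added, and
\begin{equation}\label{E13}
\E\sup_{s\le t\le T}|X(t)|^2+\E\int_s^T|X|_V^2\d t\le C_T\,\E\Big(|x|^2+\int_s^T\Big(|f|_{V^\star}^2+\sum_k|g_k|^2\Big)\d t\Big).
\end{equation}

\begin{definition}\label{D11}
A family $\X(s,t;\omega)\in L(H,H)$, $0\le s\le t$, $\omega\in\Omega$, is a \emph{stochastic flow} for \eqref{E11} if:
\begin{itemize}
\item[(i)] for each $s$ and $x$, with probability one $\X(s,t)x=X^x_s(t)$ for all $t\ge s$;
\item[(ii)] for each $s\le t$, with probability one $\X(t,r)\X(s,t)=\X(s,r)$ for all $r\ge t$.
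\end{itemize}
The flow is \emph{perfect} if the identity in (ii) holds for every $\omega$ and all $s\le t\le r$.
\end{definition}

\begin{remark}
A flow in this sense is often called a random evolution operator. The definition in \cite{GP} corresponds to a perfect flow. Under either definition the main difficulty is the same: \eqref{E13} controls one initial value at a time, whereas a flow requires a bound that is uniform over the unit ball.
\end{remark}

Skorokhod \cite{Sk} discovered that such a bound can fail in infinite dimensions. For parabolic equations the question was taken up around 1990. Flandoli and Schauml\"offel \cite{FS} treated scalar second order equations in bounded domains. Brze\'zniak and Flandoli \cite{BF} and Flandoli \cite{F91,F95} developed a general approach, in which regularity estimates for the equation or its adjoint show that the solution operator is Hilbert--Schmidt. In a domain such estimates are a serious restriction, since gradient noise destroys smoothness at the boundary unless it satisfies compatibility conditions; see \cite{F95} and the recent paper \cite{Du}.

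For bounded noise operators, flows were constructed by Mohammed, Zhang and Zhao \cite{MZZ} and by Goldys and Peszat \cite{GP}. The latter paper, which is our starting point, obtains flows in Schatten classes when $\sum_k\|B_k\|^2<+\infty$, and analyses the diagonal case, where the flow can be of trace class without being integrable. Stochastic characteristics \cite{Ku,ASV} and rough path energy methods \cite{HH} do reach first order noise, but they are designed for scalar equations with smooth noise coefficients, mostly on spaces without boundary. For measurable coefficients there are strong estimates of individual solutions \cite{DG}, which are not uniform in the initial value.

To our knowledge, two basic questions have remained open. Does every coercive system with smooth coefficients in a smooth bounded domain have a flow? Can a uniformly parabolic differential equation in a bounded domain fail to have one? We answer both in the affirmative.

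The main tool is a necessary and sufficient condition for the existence of a flow (Theorem \ref{T21}). It reduces the problem to the scalar functionals $x\mapsto\langle X^x_s(t),y\rangle$, allows random coefficients, and involves no moments. Its proof applies Nash's interpolation argument \cite{Na}, along the paths, to the Hilbert--Schmidt norm of the solution operator. To check the condition for systems (Theorem \ref{T22}) we combine the parameter trick of \cite{An,EPS} with a small shift in the scale of Sobolev spaces, in the spirit of \cite{Sh}. No higher normal derivatives are needed, which is why the noise is unrestricted at the boundary. When the adjoint pair is also coercive, we obtain a perfect flow with no smoothness at all (Theorem \ref{T23}). The counterexample (Theorem \ref{T24}) is built by repeated insertion of finer and finer structures, a device familiar from elliptic equations with measurable coefficients, see e.g. \cite{Fa}.

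Section \ref{S2} contains the statements, the proofs of the first three theorems, and examples. Section \ref{S3} deals with the heat equation with gradient noise.

\section{Main results}\label{S2}
Choose an orthonormal basis $(e_n)$ of $H$ and numbers $0<\lambda_1\le\lambda_2\le\ldots$ such that $|u|_V^2=\sum_n\lambda_n\langle u,e_n\rangle^2$. Let $\Lambda$ be the self-adjoint operator with $\Lambda e_n=\lambda_ne_n$. Our assumption on the eigenvalues is
\begin{equation}\label{E21}
\sum_{n}\frac1{n\lambda_n}<+\infty,\qquad\text{or equivalently}\qquad\sum_i\frac1{\lambda_{2^i}}<+\infty.
\end{equation}
It holds as soon as $\lambda_n\ge c(\log n)^{1+\eps}$. The Schatten classes are denoted by $\mathbb S^p$ and their norms by $\|\cdot\|_p$. For $y\in H$ and $\nu>0$ put
$$
q(s,t;y):=\sum_j\langle X^{e_j}_s(t),y\rangle^2,\qquad Z_\nu(s,t):=\sum_nn^{-\nu}q(s,t;e_n).
$$
By \eqref{E13}, on the event $\{q(s,t;y)<+\infty\}$ we have, for each $x$ and almost surely,
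\begin{equation}\label{E22}
\langle X^x_s(t),y\rangle=\langle x,y'\rangle,\qquad\text{where } y':=\sum_j\langle X^{e_j}_s(t),y\rangle e_j,\quad|y'|^2=q(s,t;y).
\end{equation}
Thus $q$ is almost surely finite exactly when this functional of $x$ has a bounded version.

\begin{theorem}\label{T21}
Assume \eqref{E21}. The following are equivalent.
\begin{itemize}
\item[(i)] Equation \eqref{E11} has a stochastic flow.
\item[(ii)] For all $s<t$ and $y\in H$ we have $q(s,t;y)<+\infty$, $\P$-a.s.
\item[(iii)] For some $\nu>0$, every $s$, and almost every $t>s$ we have $Z_\nu(s,t)<+\infty$, $\P$-a.s.
\item[(iv)] Equation \eqref{E11} has a stochastic flow $\X$ such that for each $s$, $\P$-a.s., the mapping $t\mapsto\X(s,t)$ is continuous from $(s,+\infty)$ into $\mathbb S^1$.
\end{itemize}
If these conditions hold and $\E Z_\nu(s,t)<+\infty$ for almost every $t>s$, then $\E\|\X(s,t)\|_2^2<+\infty$ for all $t>s$.
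\end{theorem}

Next, let $\O\subset\R^d$ be a bounded domain with $C^\infty$ boundary and let $m,N\ge1$. Take $H=L^2(\O;\R^N)$, and let $V$ be either $H^m_0(\O;\R^N)$ (Dirichlet conditions) or $H^m(\O;\R^N)$ (natural boundary conditions). Consider
\begin{equation}\label{E23}
\langle Au,v\rangle=-\sum_{|\alpha|,|\beta|\le m}\int_\O a_{\alpha\beta}D^\beta u\cdot D^\alpha v\,\d\xi,\qquad
B_ku=\sum_{|\alpha|\le m}b_{k\alpha}D^\alpha u,
\end{equation}
where $a_{\alpha\beta}$ and $b_{k\alpha}$ are progressively measurable $N\times N$ matrices depending on $(t,\omega,\xi)$.

\begin{theorem}\label{T22}
Assume that the pair \eqref{E23} is coercive, that its coefficients are smooth in $\xi$, and that for every multi-index $\gamma$ the functions $|D^\gamma a_{\alpha\beta}|$ and $\sum_k|D^\gamma b_{k\alpha}|^2$ are bounded uniformly in $(t,\omega,\xi)$. Then \eqref{E11} has a stochastic flow. It is of trace class for $s<t$, and $\E\|\X(s,t)\|_2^2<+\infty$.
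\end{theorem}

\begin{theorem}\label{T23}
Assume \eqref{E21}, and let $A$ and $B_k$ be independent of $(t,\omega)$. Suppose that the adjoints $B_k^\star\in L(H,V^\star)$ map $V$ into $H$ and that the pair $(A^\star,B^\star)$ is coercive as well. Then \eqref{E11} has a perfect flow such that $(s,t)\mapsto\X(s,t;\omega)$ is continuous from $\{s<t\}$ into $\mathbb S^1$ for every $\omega$. Moreover, $\E\|\X(s,t)\|_2^2<+\infty$ for $s<t$.
\end{theorem}

Finally, let $\O\subset\R^d$ be any nonempty bounded open set, $H=L^2(\O)$ and $V=H^1_0(\O)$. Given measurable vector fields $b_k\colon\O\to\R^d$, consider
\begin{equation}\label{E24}
\d X=\Delta X\d t+\sum_kb_k\cdot\nabla X\,\d W_k,\qquad Q_b(\xi):=\frac12\sum_kb_k(\xi)\otimes b_k(\xi).
\end{equation}
The usual stochastic parabolicity condition, $Q_b\le(1-\delta)I$ for some $\delta>0$, implies \eqref{E12}. It restricts the largest eigenvalue of $Q_b$. For flows the relevant quantity turns out to be the trace.

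\begin{theorem}\label{T24}
\begin{itemize}
\item[(i)] If $\operatorname{ess\,sup}\Tr Q_b<1$, then \eqref{E24} has a stochastic flow. It is of trace class for $s<t$, and $\E\|\X(s,t)\|_2^2<+\infty$.
\item[(ii)] Let $d\ge2$ and $\kappa>1$. There are $\delta>0$ and $b_k\in C_c^\infty(\O;\R^d)$, only finitely many of which are nonzero on any compact subset of $\O$, such that
$$
Q_b\le(1-\delta)I,\qquad\Tr Q_b\le\kappa,
$$
and $q(0,t;\one)=+\infty$, $\P$-a.s., for every $t>0$. In particular \eqref{E24} has no stochastic flow, and even $x\mapsto\int_\O X^x_0(t)\d\xi$ has no bounded version.
\end{itemize}
\end{theorem}

\subsection{Proof of Theorem \ref{T21}}
Trivially (iv) implies (i). If there is a flow, then $q(s,t;y)=|\X(s,t)^\star y|^2$, so (i) implies (ii).

Assume (ii) and fix $s<t$. Let $g_n$ be independent $\mathcal N(0,1)$ variables on an auxiliary probability space, and let $y=\sum_nn^{-1}g_ne_n$. By Fubini's theorem, for almost every $\omega$ the centred Gaussian sequence $(\langle X^{e_j}_s(t;\omega),y\rangle)_j$ lies in $\ell^2$ almost surely. By Fernique's theorem its variances are summable. Their sum is $Z_2(s,t;\omega)$, which gives (iii).

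Assume now (iii). Replacing $A$ by $A-K/2$ multiplies the solutions by $\e^{-K(t-s)/2}$, so we may omit the term $K|u|^2$ in \eqref{E12}. For notational convenience take $s=0$, and write $X^x=X^x_0$ and $Z(t)=Z_\nu(0,t)$. For a finite set $J$ of indices let
$$
Y_J(t):=\sum_{j\in J}|X^{e_j}(t)|^2,\qquad D_J(t):=\sum_{j\in J}|X^{e_j}(t)|_V^2.
$$
By It\^o's formula and \eqref{E12}, $Y_J+\delta\int_0^\cdot D_J\d r$ is a continuous nonnegative local supermartingale. Separating the coordinates with $n<M$ from the others, we get
\begin{equation}\label{E25}
D_J(t)\ge\lambda_M\Big(Y_J(t)-\sum_{n<M}q(0,t;e_n)\Big)\ge\lambda_M\big(Y_J(t)-M^\nu Z(t)\big),\qquad M\ge1.
\end{equation}

Fix $R>0$ and define
$$
l_i:=2R\,2^{i\nu},\qquad\tau_i:=\inf\{t\ge0\colon Y_J(t)\le l_i\}.
$$
Then $\tau_{i+1}\le\tau_i$, and $\tau_i=0$ for large $i$. If $t<\tau_i$ and $Z(t)\le R$, then \eqref{E25} with $M=2^i$ gives $D_J(t)\ge\lambda_{2^i}l_i/2$. On the other hand, the supermartingale property after time $\tau_{i+1}$ gives
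$$
\delta\,\E\int_{\tau_{i+1}}^{+\infty}D_J\d r\le l_{i+1}=2^\nu l_i.
$$
Hence the expected time spent in $\{Z\le R\}$ between $\tau_{i+1}$ and $\tau_i$ is at most $2^{\nu+1}/(\delta\lambda_{2^i})$. Summing over $i\ge I$,
\begin{equation}\label{E26}
\E\int_0^{\tau_I}\one_{\{Z(r)\le R\}}\d r\le\eps_I:=\frac{2^{\nu+1}}\delta\sum_{i\ge I}\frac1{\lambda_{2^i}},
\end{equation}
and $\eps_I\to0$ by \eqref{E21}. After time $\tau_I$ the process $Y_J$ is a nonnegative supermartingale starting below $l_I$. Therefore, for $t,L>0$,
$$
\P\big(Y_J(t)>L\big)\le\P(\tau_I>t)+\frac{l_I}L\le\P\Big(\int_0^t\one_{\{Z(r)\le R\}}\d r<\frac t2\Big)+\frac{2\eps_I}t+\frac{l_I}L.
$$
The right-hand side does not depend on $J$. By (iii) it can be made arbitrarily small by choosing first $R$, then $I$, and then $L$. We conclude that $\sum_j|X^{e_j}(t)|^2<+\infty$, $\P$-a.s., for every $t>0$.

The maximal inequality for supermartingales gives, for $\eta>0$,
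$$
\P\Big(\sup_{r\ge t}Y_J(r)>\eta\Big)\le\E\min\{1,Y_J(t)/\eta\}.
$$
Applying this to the tails of the series, we see that $\sum_j|X^{e_j}(r)|^2$ converges uniformly on $[t,+\infty)$ almost surely, for every $t>0$. Thus, for every $s$ and outside a null set, the formula
$$
\X(s,t)x:=\sum_j\langle x,e_j\rangle X^{e_j}_s(t),\qquad t>s,
$$
defines a continuous $\mathbb S^2$-valued function of $t$. We put $\X(s,s)=I$.

If $x$ is $\mathfrak F_s$-measurable and square integrable, then the partial sums of this series solve \eqref{E11} with the projections of $x$ as initial values. By \eqref{E13}, $\X(s,\cdot)x$ is the solution starting from $x$. This gives (i) of Definition \ref{D11}, and (ii) then follows from uniqueness. In particular $\X(s,t)=\X(r,t)\X(s,r)$ almost surely, for all rational $r>s$ and all $t>r$. Since the product is continuous from $\mathbb S^2\times\mathbb S^2$ into $\mathbb S^1$, (iv) follows.

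For the last assertion, repeat the derivation of \eqref{E26} for the deterministic functions $\E Y_J$, $\E D_J$ and $\E Z$. They satisfy \eqref{E25}, and $\E Y_J+\delta\int_0^\cdot\E D_J\d r$ is continuous and nonincreasing. Choose $R$ such that $\E Z\le R$ on more than half of $[0,t]$, and $I$ such that $\eps_I<t/2$. Then the deterministic time $\tau_I$ does not exceed $t$, so $\E Y_J(t)\le l_I$ for all $J$. \qed

\subsection{Proof of Theorem \ref{T22}}
We equip $V$ with the standard norm of $H^m$. Let $H_z=D(\Lambda^z)$ and $H_{-z}=H_z^\star$ for $z\ge0$, so that $V=H_{1/2}$. Let $H^\sigma$ be the Sobolev spaces on $\O$, and let $\varrho$ be the distance to $\partial\O$. We use the following classical facts, see \cite[Chapter 7]{Fo} and \cite[Chapter 1]{LM}.
\begin{itemize}
\item[(a)] $\lambda_n\asymp n^{2m/d}$, and $H_j\subset H^{2mj}$ for $j=1,2,\ldots$.
\item[(b)] $H_z=H^{2mz}$ for $|2mz|<1/2$.
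\item[(c)] $|\varrho^{-\sigma}f|\le C_\sigma|f|_{H^\sigma}$ for $0\le\sigma<1/2$.
\end{itemize}
By (a), condition \eqref{E21} holds and each norm $\|e_n\|_{C^\ell(\overline\O)}$ grows at most polynomially in $n$. In view of Theorem \ref{T21} it is therefore enough to prove that, for a fixed integer $\ell>d/2$ and all $s<t$,
\begin{equation}\label{E27}
\E\,q(s,t;y)\le C_{s,t}\|y\|^2_{C^{\ell+1}(\overline\O)},\qquad y\in C^\infty(\overline\O;\R^N).
\end{equation}
Fix $s,t,y$, and define $R\colon H\to L^2(\Omega)$ by $Rx=\langle X^x_s(t),y\rangle$. The left-hand side of \eqref{E27} is $\|R\|_2^2=\|R^\star\|_2^2$.

\emph{Step 1: a small shift of the scale.} Let $|z|\le z_0:=1/(8m)$. By (a), (b) and interpolation, $D^\alpha$ maps $H_{1/2+z}$ boundedly into $H_z$ for $|\alpha|\le m$. Multiplication by a $C^1$ function is bounded on $H_z$, and multiplication by an $\ell^2$-valued $C^1$ function is bounded from $H_z$ to $\ell^2(H_z)$. This follows by interpolating between $L^2$ and $H^1$, and by duality for $z<0$. Consequently, for any pair of the form \eqref{E23},
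$$
A_z:=\Lambda^zA\Lambda^{-z}\in L(V,V^\star),\qquad B_z:=(\Lambda^zB_k\Lambda^{-z})_k\in L(V,\ell^2(H)),
$$
with norms bounded by a constant times the $C^1$ norm of the coefficients. After complexification the same bounds hold in the strip $|\operatorname{Re}z|\le z_0$, because $\Lambda^{i\tau}$ is unitary. The matrix entries of $A_z$ and $B_z$ in the basis $(e_n)$ are analytic in $z$, so Cauchy's estimate yields
\begin{equation}\label{E28}
\|A_z-A\|+\|B_z-B\|\le C|z|,\qquad|z|\le z_0/2.
\end{equation}

\emph{Step 2: a family of diffeomorphisms.} Fix $\xi_0\in\overline\O$ and smooth coordinates $w=(w',w_d)$ centred at $\xi_0$. If $\xi_0\in\partial\O$, we require that locally $\O=\{w_d>0\}$. Let $\chi$ be a cutoff function supported in the chart and equal to $1$ near $\xi_0$. For an interior point we take $\chi$ supported in $\O$. For $\theta\in\R^d$ let $\Phi_\theta$ be the time one map of the vector field
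$$
\chi\sum_{i\le d}\theta_i\partial_{w_i}\quad\text{if }\xi_0\in\O,\qquad
\chi\Big(\sum_{i<d}\theta_i\partial_{w_i}+\theta_dw_d\partial_{w_d}\Big)\quad\text{if }\xi_0\in\partial\O.
$$
It is a diffeomorphism of $\overline\O$ that depends smoothly on $\theta$. For small $w$ and $\theta$ it equals $w+\theta$ in the first case and $(w'+\theta',\e^{\theta_d}w_d)$ in the second.

The operator $G_\theta u:=(\det D\Phi_\theta)^{1/2}u\circ\Phi_\theta$ is orthogonal on $H$ and is an isomorphism of $V$. By the chain rule and a change of variables, $A^\theta:=G_\theta AG_\theta^{-1}$ and $B_k^\theta:=G_\theta B_kG_\theta^{-1}$ are again of the form \eqref{E23}. Their coefficients are smooth in $(\theta,\xi)$, with bounds uniform in $(t,\omega)$, and $(A^0,B^0)=(A,B)$.

Let $\mathbb V$ and $\mathbb F$ be the $L^2$ spaces of progressively measurable processes on $[s,t]$ with values in $V$ and in $V^\star\times\ell^2(H)$, respectively. For $0<\eps\le z_0/2$ put
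$$
P_\theta u:=\big((A^\theta_{-\eps}-A)u,\ (B^\theta_{-\eps}-B)u\big).
$$
By Step 1, $\theta\mapsto P_\theta$ is smooth with values in $L(\mathbb V,\mathbb F)$, and $\|P_\theta\|\le C(\eps+|\theta|)$ for $|\theta|\le1$.

Write the solution of \eqref{E11} with forcing $(f,g)$ as $\mathcal U_0x+\mathcal U(f,g)$. By \eqref{E13}, $\mathcal U_0$ and $\mathcal U$ are bounded into $\mathbb V$ and, after evaluation at time $t$, into $L^2(\Omega;H)$. Fix $\eps$ and $\theta_0>0$ so small that $\|\mathcal UP_\theta\|_{L(\mathbb V,\mathbb V)}\le1/2$ on $\Theta:=[-\theta_0,\theta_0]^d$. The equation $u=\mathcal U_0x+\mathcal UP_\theta u$ is then uniquely solved by a Neumann series, and $\Sigma_\theta x:=u(t)$ defines a smooth function of $\theta\in\Theta$ with values in $L(H,L^2(\Omega;H))$.

The process $\Lambda^{-\eps}G_\theta X^x_s$ solves \eqref{E11} with the pair $(A^\theta_{-\eps},B^\theta_{-\eps})$. Hence
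$$
\Lambda^{-\eps}G_\theta X^x_s(t)=\Sigma_\theta\Lambda^{-\eps}G_\theta x.
$$
By (b) we have $G_\theta y\in H_\eps$. So for $\zeta\in L^2(\Omega)$, $h:=R^\star\zeta$ and $x\in H$,
$$
\langle G_\theta h,x\rangle=\E\big[\zeta\,RG_\theta^{-1}x\big]=\E\big[\zeta\,\langle\Sigma_\theta\Lambda^{-\eps}x,\Lambda^\eps G_\theta y\rangle\big],
$$
that is,
\begin{equation}\label{E29}
G_\theta h=\Lambda^{-\eps}\Sigma_\theta^\star\big(\zeta\,\Lambda^\eps G_\theta y\big).
\end{equation}

\emph{Step 3: the Hilbert--Schmidt bound.} Let $\sigma=2m\eps$, and normalize $\E\zeta^2=1$ and $\|y\|_{C^{\ell+1}}=1$. The function $\theta\mapsto G_\theta y$ is bounded in $C^\ell(\Theta;H^1)$. By \eqref{E29}, (b) and (c), the function $\theta\mapsto\varrho^{-\sigma}G_\theta h$ is bounded in $C^\ell(\Theta;H)$, and hence in $L^2(\O;H^\ell(\Theta))$. The Sobolev embedding in the variable $\theta$ gives
\begin{equation}\label{E210}
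\int_\O\varrho(\xi)^{-2\sigma}\operatorname*{ess\,sup}_{\theta\in\Theta}\big|h(\Phi_\theta\xi)\big|^2\,\d\xi\le C.
\end{equation}
Suppose that $\xi_0\in\partial\O$. Decreasing $\theta_0$ if necessary, consider the boxes
$$
D_i:=\big\{|w_j|<\theta_0/2\text{ for }j<d,\quad\e^{-(i+1)\theta_0}\le w_d/\theta_0<\e^{-i\theta_0}\big\},\qquad i=0,1,\ldots
$$
For each $\xi\in D_i$, the map $\theta\mapsto\Phi_\theta\xi$ is a diffeomorphism of $\Theta$ onto a set containing $D_i$. Since $\varrho\le C\e^{-i\theta_0}$ on $D_i$, it follows from \eqref{E210} that
$$
|D_i|\,\|R^\star\zeta\|^2_{L^\infty(D_i)}\le C\e^{-2\sigma\theta_0i},
$$
where $|D|$ denotes the Lebesgue measure of a set $D$.

An operator of norm $c$ from a Hilbert space into $L^\infty(D;\R^N)$ is Hilbert--Schmidt into $L^2(D;\R^N)$, with squared norm at most $N|D|c^2$. Therefore $\sum_i\|\one_{D_i}R^\star\|_2^2\le C$. For $\xi_0\in\O$ the same argument applies to the single cube $\{|w_j|<\theta_0/2,\ j\le d\}$. Thus each point of $\overline\O$ has a neighbourhood $D$ with $\|\one_{D\cap\O}R^\star\|_2\le C$, and \eqref{E27} follows by compactness. \qed

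\subsection{Proof of Theorem \ref{T23}}
Let $A$ and $B_k$ be independent of $(t,\omega)$, and let $S(t)$ be the analytic semigroup generated by $A$. For $t>0$ it maps $V^\star$ into $V$. The solution is a square integrable functional of $(W_k)$ and satisfies the mild form of \eqref{E11}. Projecting that identity on successive Wiener chaoses gives the well-known expansion (see e.g. \cite{LR})
\begin{multline}\label{E211}
X^x_s(t)=\sum_{n\ge0}\sum_{k_1,\ldots,k_n}\int_{s<t_1<\cdots<t_n<t}S(t-t_n)B_{k_n}\cdots S(t_2-t_1)B_{k_1}S(t_1-s)x\\
\d W_{k_1}(t_1)\cdots\d W_{k_n}(t_n).
\end{multline}

Fix $r>0$. Let $Y^y_r$ be the solution of the equation with the pair $(A^\star,B^\star)$, started from $y$ at time $0$ and driven on $[0,r]$ by the reversed processes $W_k(r)-W_k(r-\cdot)$. Multiple Wiener integrals are invariant under time reversal. Comparing the expansions \eqref{E211} of the two equations, we find
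\begin{equation}\label{E212}
\langle X^x_s(r),y\rangle=\langle x,Y^y_r(r-s)\rangle,\qquad\P\text{-a.s.},\quad s\le r.
\end{equation}
Hence $\E\,q(s,r;y)=\E|Y^y_r(r-s)|^2\le C|y|^2$. Theorem \ref{T21} gives a flow $\X_0$ with the required moment bound. By symmetry it also applies to the adjoint equation, whose solution operator $\mathcal Y_r$ is therefore continuous from $(0,r]$ into $\mathbb S^2$. By \eqref{E212}, $\mathcal Y_r(r-s)^\star=\X_0(s,r)$ almost surely, for each $s<r$.

For rational $r$ and $s<r<t$ put
$$
\X(s,t):=\X_0(r,t)\,\mathcal Y_r(r-s)^\star.
$$
This is a jointly continuous $\mathbb S^1$-valued function, and for fixed $(s,t)$ it equals $\X_0(s,t)$ almost surely. Outside one null set, the definitions for different $r$ agree at rational times, and the composition identity holds at rational times. By continuity both statements extend to all times. Put $\X(s,s)=I$, and on the null set put $\X(s,t)=0$ for $s<t$. The result is a perfect flow. \qed

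\begin{remark}
Condition \eqref{E21} is close to optimal. Take $\lambda_k=\log(k+2)$, $A=-\Lambda$ and $B_k=\lambda_k^{1/2}e_k\otimes e_k$, a special case of the diagonal equations of \cite[Section 4]{GP}. This pair is coercive and equal to its adjoint. We have $X_0^{e_k}(t)=\zeta_k(t)e_k$ with $\zeta_k(t)=\exp\{\lambda_k^{1/2}W_k(t)-\frac32\lambda_kt\}$. Since $\E\zeta_k(t)^2\le1$, condition (ii) of Theorem \ref{T21} holds. However, $\limsup_k\log\zeta_k(t)/\log k=\sqrt{2t}-\frac32t$ is positive for $0<t<8/9$, so there is no flow.

Some restriction on $A$ is needed even for one bounded noise operator. On $\ell^2(\mathbb C^2)$ let $A(u_n,v_n)=(2\pi inu_n,0)$ and $B(u_n,v_n)=(0,u_n)$, $n\ge1$. Then $v_n(1)=v_n(0)+u_n(0)\int_0^1\e^{2\pi int}\d W(t)$. These integrals are independent and identically distributed Gaussian variables, so they are unbounded and there is no flow. Thus \cite[Theorem 2.3]{GP}, stated there for an arbitrary generator $A$, requires an additional hypothesis. We do not use that result.
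\end{remark}

\begin{remark}
Suppose that the coefficients in Theorem \ref{T22}, \ref{T23} or \ref{T24}(i) do not depend on $(t,\omega)$. Then $\X(n,n+1)$ are independent identically distributed compact operators with square integrable norms, and Ruelle's theorem \cite{Ru} provides a discrete Lyapunov spectrum. We do not claim that the flows in Theorems \ref{T22} and \ref{T24}(i) are perfect.
\end{remark}

\begin{example}
Let $\O$ be an arbitrary bounded open set and $V=H^1_0(\O)$. Let
$$
Au=\dv(a\nabla u),\qquad B_ku=b_k\cdot\nabla u+c_ku,
$$
with measurable coefficients depending only on $\xi$. Assume that $a$ and $\sum_k\big(|b_k|^2+|c_k|^2+(\dv b_k)^2\big)$ are bounded, and that $a-Q_b\ge\delta I$ in the sense of quadratic forms. Then $B_k^\star u=-b_k\cdot\nabla u+(c_k-\dv b_k)u$, and Theorem \ref{T23} gives a perfect flow. By Theorem \ref{T24}(ii), the assumption on $\dv b_k$ cannot be dropped.

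The same computation covers the Stokes system with no-slip boundary conditions. Here $A=\Pi\Delta$ and $B_ku=\Pi(b_k\cdot\nabla u+c_ku)$, where $\Pi$ is the Helmholtz projection, the $c_k$ are matrices, and $Q_b\le(1-\delta)I$.
\end{example}

\section{Heat equation with gradient noise}\label{S3}
In this section we prove Theorem \ref{T24}. We give $V=H^1_0$ the norm $|\nabla u|$. Then $\lambda_n\ge cn^{2/d}$ are the Dirichlet eigenvalues, $S(t)$ is the Dirichlet heat semigroup, and $B_k^\star f=-\dv(b_kf)$. The equation is autonomous, so it suffices to consider $s=0$, and we write $X^x=X^x_0$.

\subsection{Proof of Theorem \ref{T24}(i)}
For $\mu>0$ and $g\in V^\star$ let
$$
|g|_\mu^2:=\sum_n\frac{\langle g,e_n\rangle^2}{\mu+\lambda_n}=2\int_0^{+\infty}\e^{-2\mu t}|S(t)g|^2\d t.
$$
This norm is dual to $(\mu|v|^2+|\nabla v|^2)^{1/2}$, hence $|B_k^\star f|_\mu\le|b_kf|$. Fix $y\in H$. For a Borel set $F\subset\O$ define
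$$
a_n(F):=\sum_{k_1,\ldots,k_n}\int_{\R_+^{n+1}}\e^{-2\mu(t_0+\cdots+t_n)}\big|\one_FS(t_0)B_{k_1}^\star S(t_1)\cdots B_{k_n}^\star S(t_n)y\big|^2\d t_0\cdots\d t_n.
$$
If $(f_j)$ is an orthonormal basis of $L^2(F)$, then by \eqref{E211}
\begin{equation}\label{E31}
\int_0^{+\infty}\e^{-2\mu t}\sum_j\E\langle X^{f_j}(t),y\rangle^2\d t=\sum_{n\ge0}a_n(F).
\end{equation}
For $n\ge1$ write $\psi=S(t_1)B_{k_2}^\star\cdots B_{k_n}^\star S(t_n)y$. Integration in $t_0$ gives
\begin{equation}\label{E32}
a_n(\O)=\sum_{k_2,\ldots,k_n}\int_{\R_+^n}\e^{-2\mu(t_1+\cdots+t_n)}\,\frac12\sum_k|B_k^\star\psi|_\mu^2\,\d t_1\cdots\d t_n.
\end{equation}
Since $\frac12\sum_k|b_k\psi|^2=\int\psi^2\Tr Q_b\,\d\xi$, we obtain $a_n(\O)\le\|\Tr Q_b\|_\infty a_{n-1}(\O)$. Also $a_0(\O)\le|y|^2/(2\mu)$. Hence
$$
\int_0^{+\infty}\e^{-2\mu t}\,\E\,q(0,t;y)\d t\le C|y|^2.
$$
It follows that $\E Z_2(0,t)<+\infty$ for almost every $t$, and Theorem \ref{T21} applies. \qed

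\subsection{Insertion of fine structures}
We will use the maximum principle of \cite{Kr} in the following form. Let $u$ be an adapted, $L^2(U)$-continuous weak solution of a parabolic equation \eqref{E24} in an open set $U$, with $u\in L^2(\Omega\times(s,T);H^1(U))$. If $u^+\in H^1_0(U)$ for almost all $(t,\omega)$ and $u(s)\le0$, then $u\le0$. It implies:
\begin{itemize}
\item[(P)] The solution with a nonnegative initial value is nonnegative. It dominates the solution of the Dirichlet problem in any smaller open set, with the restricted initial value.
\end{itemize}

Let $\K=(0,1)^d$. A \emph{field} is a finite family $b=(b_k)$ of measurable vector fields on $\K$ with $Q_b\le(1-\delta)I$ for some $\delta>0$. For equation \eqref{E24} on $\K$ define
$$
R_{b,t}\colon L^2(\K)\to L^2(\Omega),\quad R_{b,t}x:=\int_\K X^x(t)\d\xi,\qquad
\Gamma(b,t,F):=\big\|R_{b,t}|_{L^2(F)}\big\|_2^2.
$$
Thus $\Gamma(b,t,F)\in[0,+\infty]$ is the mean square, on $F$, of the density of the random functional $R_{b,t}$. It is additive in $F$. For any bounded $R\colon L^2(F)\to L^2(\Omega)$,
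\begin{equation}\label{E33}
\|R\|_2^2=\sup\sum_D|D|^{-1}\E(R\one_D)^2,
\end{equation}
where the supremum is over the partitions of $F$ by dyadic grids. In particular, if $0\le R_1x\le R_2x$ for all $x\ge0$, then $\|R_1\|_2\le\|R_2\|_2$.

Our plan is to find a field that vanishes on a set $F$ and satisfies $\Gamma(b,t,F)>1$. Small copies of it can then be placed inside $F$ without increasing $Q_b$, and this multiplies the values of $\Gamma$.

A \emph{grid set} is a subset of $\K$ that is, up to a null set, a union of cubes of a grid $n^{-1}\mathbb Z^d$. Given a grid set $D$, we let $\eps\to0$ along those reciprocals of integers for which $D$ is tiled by cells $\eps(z+\K)$, $z\in\mathbb Z^d$. For a field $b'$ and a grid set $F'$ let
$$
b'_\eps:=\Big(b'_k(\xi/\eps-z)\one_{\eps(z+\K)}(\xi)\Big)_{k,z},\qquad F'_\eps:=\bigcup_z\eps(z+F'),
$$
where $z$ runs over the cells of $D$. Each member of $b'_\eps$ is driven by its own new Wiener process. By parabolic scaling, the Dirichlet problem in one cell at time $\eps^2t'$ is a copy of the problem for $b'$ in $\K$ at time $t'$.

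\begin{lemma}\label{L31}
Let $b$ and $b^\eps$ be fields with the same index set, such that $b^\eps_k\to b_k$ weakly$^\star$ in $L^\infty$ and $Q_{b^\eps}\le(1-\delta)I$ with a fixed $\delta>0$. Let $t,t'>0$. Then
\begin{align}
\liminf_{\eps\to0}\Gamma(b^\eps,t,D)&\ge\Gamma(b,t,D),\label{E34}\\
\liminf_{\eps\to0}\Gamma(b^\eps,t,F'_\eps)&\ge|F'|\,\Gamma(b,t,D).\label{E35}
\end{align}
If the joint families $b^\eps\cup b'_\eps$ are fields, then also
\begin{equation}\label{E36}
\liminf_{\eps\to0}\Gamma(b^\eps\cup b'_\eps,t,F'_\eps)\ge\Gamma(b,t,D)\,\Gamma(b',t',F').
\end{equation}
\end{lemma}

\begin{proof}
For $u\in V$ we have $b_k^\eps\cdot\nabla u\to b_k\cdot\nabla u$ weakly in $H$, and $S(r)\colon H\to V$ is compact for $r>0$. Hence the kernels in \eqref{E211} converge pointwise. They are bounded in $L^2$ by \eqref{E13}, so
\begin{equation}\label{E37}
R_{b^\eps,t}x\to R_{b,t}x\quad\text{weakly in }L^2(\Omega),\qquad x\in H.
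\end{equation}
This and Fatou's lemma give \eqref{E34}. Inequality \eqref{E35} follows from \eqref{E36} by taking $b'$ empty and letting $t'\to0$, since then $\Gamma(b',t',F')=|\one_{F'}S(t')\one|^2\to|F'|$.

To prove \eqref{E36}, fix $0<h<t$ and let $\tau=\eps^2t'<h/2$. Take the conditional expectation with respect to the increments of the new Wiener processes on $[0,\tau]$ and of the old ones on $[h,t]$. This does not increase Hilbert--Schmidt norms. By \eqref{E211}, it amounts to switching off the new noise after time $\tau$ and the old noise before time $h$. The conditioned operator is therefore $x\mapsto L_\eps\widetilde X^x(\tau)$, where $\widetilde X$ is the solution for the field $b'_\eps$, and
$$
L_\eps g:=\int_\K X_h^{S(h-\tau)g}(t)\,\d\xi
$$
is computed with the field $b^\eps$. The operator $L_\eps$ is positive and is independent of $\widetilde X$. By (P) and \eqref{E33}, the norm does not increase if we replace $\widetilde X^x(\tau)$ by $P_\eps x$, the sum of the solutions of the Dirichlet problems in the separate cells at time $\tau$.

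Let $(\zeta_i)$ be an orthonormal basis of the square integrable functionals of the old noise. Let $(f_j)$ be an orthonormal basis of $L^2(F')$, and let $f_{j,z}$ be the normalized copy of $f_j$ in the cell $z$. We have shown that
\begin{equation}\label{E38}
\Gamma(b^\eps\cup b'_\eps,t,F'_\eps)\ge\sum_{i,j}\mathcal Q_{j,\eps}(L_\eps^\star\zeta_i),\qquad
\mathcal Q_{j,\eps}(\phi):=\sum_z\E\langle P_\eps f_{j,z},\phi\rangle^2.
\end{equation}
Define $L$ in the same way as $L_\eps$, with the field $b$ and $\tau=0$. The operators $S(h-\tau)$ converge in norm to the compact operator $S(h)$. Together with \eqref{E37} on the interval $[h,t]$, this gives $L_\eps^\star\zeta_i\to L^\star\zeta_i$ strongly in $H$.

The function $P_\eps f_{j,z}$ is supported in its cell and $\E|P_\eps f_{j,z}|^2\le1$. Hence $\mathcal Q_{j,\eps}(\phi)\le|\phi|^2$. For $\phi\in C(\overline\K)$, scaling and the convergence of Riemann sums give
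$$
\mathcal Q_{j,\eps}(\phi)\to\E(R_{b',t'}f_j)^2\int_D\phi^2\d\xi.
$$
By the uniform bound, the same limit holds for $\mathcal Q_{j,\eps}(\phi_\eps)$ whenever $\phi_\eps\to\phi$ in $H$. Fatou's lemma in \eqref{E38} now bounds the left-hand side of \eqref{E36} from below by
$$
\Gamma(b',t',F')\,\big\|L|_{L^2(D)}\big\|_2^2.
$$
Finally, $Lx$ is the conditional expectation of $R_{b,t}x$ given the increments on $[h,t]$. It converges to $R_{b,t}x$ in $L^2(\Omega)$ as $h\to0$, and one more application of Fatou's lemma completes the proof.
\end{proof}

\subsection{Noise acting in one direction}
Let $E_i$ be the orthogonal projection of $\R^d$ onto the $i$-th coordinate axis.

\begin{lemma}\label{L32}
\begin{itemize}
\item[(i)] For $0<c<1$ and $i\le d$ there are a field $b$ and $t>0$ such that $Q_b=cE_i$ and $\Gamma(b,t,\K)>1+c$.
\item[(ii)] For every $\eta>0$ there are $c'<1$, a grid set $F$ with $|F|\le1/2$, a field $b$ and $t>0$ such that $Q_b=c'\one_{\K\setminus F}E_1$ and $\Gamma(b,t,F)>1-\eta$.
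\end{itemize}
\end{lemma}

\begin{proof}
Let first $d=1$. Fix $\mu>0$ and put
$$
\gamma(b,F):=2\mu\int_0^{+\infty}\e^{-2\mu t}\Gamma(b,t,F)\d t=2\mu\sum_na_n(F),\qquad\gamma_*:=2\mu a_0(\K)=\mu|\one|_\mu^2,
$$
where we use \eqref{E31} with $y=\one$. Note that $\gamma_*\to1$ as $\mu\to+\infty$.

Divide $\K$ into $M$ equal intervals $I_k$ and let $\sigma=(1+\mu)/M$. Let $f$ be supported in one of these intervals, and let $\hat f_n$ be its coefficients in the orthonormal cosine basis. Then
$$
|f|^2-|f'|_\mu^2=\hat f_0^2+\sum_{n\ge1}\frac{\mu}{\mu+\pi^2n^2}\hat f_n^2\le(1+\mu)\|f\|_{L^1}^2\le\sigma|f|^2.
$$
For a grid set $G$ and $c<1$, consider the field $b(G,c):=(\sqrt{2c}\,\one_{G\cap I_k})_{k\le M}$. By \eqref{E32} and the last inequality, $a_n(\K)\ge c(1-\sigma)a_{n-1}(G)$. The series $\sum_na_n(\K)$ converges by the proof of Theorem \ref{T24}(i). Summing over $n$ we obtain, for $b=b(G,c)$,
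\begin{equation}\label{E39}
\gamma(b,\K\setminus G)+(1-c+\sigma)\,\gamma(b,G)\ge\gamma_*.
\end{equation}
For $G=\K$ this reads $\gamma(b,\K)\ge\gamma_*/(1-c+\sigma)$, which will give (i).

For (ii) define rational numbers by
$$
c_0=\frac14,\qquad p_n=1-\frac{1-c_n}3,\qquad c_{n+1}=\frac{c_n}{p_n^2}.
$$
Since $p_n^2\ge1-\frac23(1-c_n)>c_n$, we have $c_n<c_{n+1}<1$. Fix $n_0$ and take $M$ so large that $\sigma\le1-c_{n_0}$. We construct grid sets $G_n$, $n\le n_0$, such that $b^n:=b(G_n,c_n)$ satisfies
\begin{equation}\label{E310}
\gamma_n:=\gamma(b^n,\K\setminus G_n)\ge\big(1-(6/7)^n\big)\gamma_*.
\end{equation}
Let $G_0=\K$. Given $G_n$, take $D=G_n$ and $F'=(0,1-p_n)$, and put $G_{n+1}=G_n\setminus F'_\eps$. As $\eps\to0$, the field $b^{n+1}$ converges weakly$^\star$ to $b^n$, because $p_n\sqrt{c_{n+1}}=\sqrt{c_n}$. Apply \eqref{E34} on $\K\setminus G_n$ and \eqref{E35} on $G_n$, then Fatou's lemma in $t$, and then \eqref{E39} with $\sigma\le1-c_n$. This gives
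$$
\liminf_{\eps\to0}\gamma_{n+1}\ge\gamma_n+\frac{1-c_n}3\gamma(b^n,G_n)\ge\gamma_n+\frac16(\gamma_*-\gamma_n).
$$
Since $5/6<6/7$, inequality \eqref{E310} holds for $n+1$ when $\eps$ is small. Moreover, $|G_n|=p_0\cdots p_{n-1}=\sqrt{c_0/c_n}>1/2$.

For general $d$, let these one-dimensional fields depend only on $\xi_i$ and point in the $i$-th direction, and extend the sets to slabs. The kernels in \eqref{E211} factorize, so $\Gamma$ is multiplied by $m(t):=|S'(t)\one|^2$, where $S'$ is the Dirichlet heat semigroup on $(0,1)^{d-1}$ ($m=1$ if $d=1$). The eigenfunction expansion shows that for each $\eta'>0$ there is $\lambda$ with $m(t)\ge(1-\eta')\e^{-2\lambda t}$ for all $t$. For $\mu>\lambda$ and the one-dimensional quantities $\Gamma,\gamma$, it follows that
$$
\sup_{t>0}m(t)\Gamma(b,t,F)\ge(1-\eta')\Big(1-\frac\lambda\mu\Big)\gamma(b,F).
$$
Choose $\eta'$ small and then $\mu$ large. Taking $M$ large yields (i), since $1/(1-c)>1+c$. Taking $n_0$ large yields (ii), with $c'=c_{n_0}$.
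\end{proof}

\subsection{Proof of Theorem \ref{T24}(ii)}
We first make the second moment large, and then turn this into an almost sure statement.

\begin{lemma}\label{L33}
Let $d\ge2$ and $\kappa>1$. There is a diagonal matrix $Q_*$, with entries in $[0,1)$ and $\Tr Q_*\le\kappa$, that has the following property. For every $M>0$ there are $t>0$ and a field $b$ such that $b_k\in C_c^\infty(\K;\R^d)$, $Q_b\le Q_*$ and $\Gamma(b,t,\K)>M^2$.
\end{lemma}

\begin{proof}
Let $c=\frac14\min\{\kappa-1,\frac12\}$. By Lemma \ref{L32} we can choose $(\beta,t)$ and $(b',t',F')$ such that
\begin{gather*}
Q_\beta=cE_2,\qquad\Gamma(\beta,t,\K)>1+c,\\
Q_{b'}=c'\one_{\K\setminus F'}E_1,\qquad\Gamma(b',t',F')>(1+c)^{-1},\qquad p:=1-|F'|\ge1/2.
\end{gather*}
Put $Q_*:=c'E_1+4cE_2$. Its entries are less than $1$ and its trace is at most $\kappa$.

Call a triple $(b,t,F)$ \emph{good} if $F$ is a grid set and $Q_b\le\one_{\K\setminus F}Q_*$. Let $\Gamma^*$ be the supremum of $\Gamma$ over good triples. Take $D=\K$ and $b^\eps=p^{-1}\one_{\K\setminus F'_\eps}\beta$. Then $b^\eps\to\beta$ weakly$^\star$, and the triple $(b^\eps\cup b'_\eps,t,F'_\eps)$ is good. Hence $\Gamma^*>1$ by \eqref{E36}.

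Now let $(b,t,F)$ and $(b',t',F')$ be any two good triples, and take $D=F$ and $b^\eps=b$. Since $b$ vanishes on $F$, the triple $(b\cup b'_\eps,t,F'_\eps)$ is good. By \eqref{E36}, $\Gamma^*\ge(\Gamma^*)^2$. Therefore $\Gamma^*=+\infty$.

It remains to multiply a field by the indicator of a slightly smaller cube and to mollify it. The bound $Q_b\le Q_*$ is preserved by Jensen's inequality, and the strict inequality $\Gamma(b,t,\K)>M^2$ is preserved by \eqref{E34}.
\end{proof}

\begin{lemma}\label{L34}
Let $b'$ be a field with $\Gamma(b',t',\K)>M^2$. Let $U$ be an open cube, tiled by cells of side $\eps$, and consider \eqref{E24} on $U$ with the rescaled copies $b'_\eps$ in all the cells. There are finite partitions $\mathcal A_\eps$ of $U$ into cubes such that the sums
$$
\Xi_\eps(t):=\sum_{D\in\mathcal A_\eps}|D|^{-1}\Big(\int_UX^{\one_D}(t)\d\xi\Big)^2
$$
satisfy, for every $T>1$,
$$
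\lim_{\eps\to0}\ \sup_{1/T\le t\le T}\P\Big(\Xi_\eps(t)^{1/2}\le M|U|^{-1/2}\int_US(T)\one\,\d\xi\Big)=0.
$$
\end{lemma}

\begin{proof}
We begin with the problem for $b'$ on $\K$. By \eqref{E33} and monotone convergence, there are a dyadic partition $\mathcal A$ of $\K$ and a constant $L$ such that the random step function
$$
f:=\sum_{D\in\mathcal A}f_D\one_D,\qquad f_D:=\min\big\{|D|^{-1}R_{b',t'}\one_D,\,L\big\}\ge0,
$$
satisfies $\alpha^2:=\E|f|^2>M^2$. Put $g:=\sum_Df_DX^{\one_D}(t')\ge0$. Then $\E|g|^2<+\infty$ and
$$
\bar g:=\E\int_\K g\,\d\xi=\E\sum_Df_D\,R_{b',t'}\one_D\ge\alpha^2.
$$

Let $\tau=\eps^2t'$. Carry out this construction in each cell of $U$, using the Dirichlet problem in that cell on $[0,\tau]$ and rescaling the variables but not the values of the functions. We obtain a partition $\mathcal A_\eps$ and $\mathfrak F_\tau$-measurable functions $f_\eps=\sum_{D\in\mathcal A_\eps}f_{\eps,D}\one_D$ and $g_\eps$ on $U$. Their restrictions to different cells are independent rescaled copies of $(f,g)$. In particular $|f_\eps|^2\to\alpha^2|U|$ in probability, and $\E|g_\eps|^2=|U|\,\E|g|^2$.

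Let $u=X_\tau^{g_\eps}$ be the solution on $U$. After time $\tau$ the process $\sum_Df_{\eps,D}X^{\one_D}$ also solves the equation, and by (P) it dominates $g_\eps$ at time $\tau$. Hence it dominates $u$ at all later times. The Schwarz inequality and the mild form of the equation give, for $t>\tau$,
\begin{equation}\label{E311}
|f_\eps|\,\Xi_\eps(t)^{1/2}\ge\int_Uu(t)\d\xi=\langle g_\eps,S(t-\tau)\one\rangle+\sum_k\int_\tau^t\langle b_k\cdot\nabla u(r),S(t-r)\one\rangle\,\d W_k(r),
\end{equation}
where $b_k$ runs over the family $b'_\eps$.

Each $b_k$ is supported in a set of measure $\eps^d$, and $0\le S(r)\one\le1$. So the second moment of the last term in \eqref{E311} is at most
$$
2\eps^d\,\E\int_\tau^t|\nabla u|^2\d r\le C\eps^d\,\E|g_\eps|^2\to0.
$$
By independence, the variance of $\langle g_\eps,S(t-\tau)\one\rangle$ is at most $\eps^d\E|g_\eps|^2$. The periodic functions $\E g_\eps$ converge weakly to the constant $\bar g$, and the set $\{S(r)\one\colon r\le T\}$ is compact in $L^2(U)$. Therefore the mean of $\langle g_\eps,S(t-\tau)\one\rangle$ converges, uniformly in $t\in[1/T,T]$, to
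$$
\bar g\int_US(t)\one\,\d\xi\ge\alpha^2\int_US(T)\one\,\d\xi>0.
$$
Since $|f_\eps|\to\alpha|U|^{1/2}$ in probability and $\alpha>M$, the assertion follows from \eqref{E311}.
\end{proof}

We can now finish the proof. Choose disjoint open cubes $U_n\subset\O$ such that each compact subset of $\O$ meets only finitely many of them. For each $n\ge2$, apply Lemma \ref{L33} with a sufficiently large $M$, and then Lemma \ref{L34} with $U=U_n$, $T=n$ and a sufficiently small $\eps$. We obtain a finite family of vector fields in $C_c^\infty(U_n;\R^d)$ with $Q\le Q_*$, and a partition $\mathcal A_n$ of $U_n$, for which the corresponding sum $\Xi_n$ satisfies
$$
\P\big(\Xi_n(t)\le n\big)\le2^{-n},\qquad1/n\le t\le n.
$$
Let $(b_k)$ be the union of these families. The cubes are disjoint, so $Q_b\le Q_*$ on $\O$, which gives the required bounds on $Q_b$ and on its trace.

Fix $t>0$, and let $X^x$ now denote the solution in $\O$. By \eqref{E22}, Bessel's inequality and (P), almost surely
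$$
q(0,t;\one)\ge\sum_{D\in\mathcal A_n}|D|^{-1}\Big(\int_\O X^{\one_D}(t)\d\xi\Big)^2\ge\Xi_n(t)\qquad\text{for all }n.
$$
By the Borel--Cantelli lemma, $q(0,t;\one)=+\infty$, $\P$-a.s. \qed

\begin{remark}
If $d=1$, or if there is only one Wiener process, then $Q_b$ has rank at most one. In these cases Theorem \ref{T24}(i) shows that stochastic parabolicity alone gives a flow. The construction above uses infinitely many Wiener processes. We leave open whether finitely many suffice, as well as the borderline case $\operatorname{ess\,sup}\Tr Q_b=1$.
\end{remark}

\end{document}
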